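\documentclass[12pt, leqno]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumerate, tikz}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Len}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\dS}{d_{\mathrm{S}}}
\newcommand{\dH}{d_{\mathrm{H}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\title{A complete initial trace theory for closed and for graphical Curve Shortening Flows}
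\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all possible initial data for the Curve Shortening Flow of embedded closed plane curves. Flows defined for positive times, with no assumption as $t \searrow 0$, are in one-to-one correspondence with the points of the completion of the space of smooth curves in an explicit \emph{spectral distance}, which is computed from the areas of the regions that two curves cut out. In particular, a sequence of flows converges smoothly for positive times if and only if the initial curves are Cauchy in this distance. The main tool is a delayed length estimate, which extends the delayed parabolic regularity of Sobnack \& Topping to curves that cross each other arbitrarily. We also show that entire graphical flows correspond exactly to distributional derivatives of continuous functions, which answers the uniqueness and domination questions of Sobnack.
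\end{abstract}

\section{Introduction}

The \emph{Curve Shortening Flow (CSF)} moves a plane curve with velocity equal to its curvature vector. Gage \& Hamilton \cite{GH} and Grayson \cite{Gr} showed that a smooth embedded closed curve, or \emph{loop}, stays smooth and embedded until its enclosed area runs out, and then disappears at a round point. The end of such a flow is therefore completely understood. This paper is about its beginning. What does a flow defined only for $t>0$ start from, and does that object determine it?

Several classes of rough initial data are known. Lauer \cite{La} proved existence and uniqueness from Jordan curves of finite length, using a length estimate which applies to approximations of any Jordan curve. Bourni \& Reiris \cite{BR} constructed flows of loops which emerge from non-compact curves. An initial datum cannot in general be just a subset of the plane, because a Jordan curve of positive measure gives different flows when approximated from inside and from outside.

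More is known for graphs, which evolve by the \emph{Graphical Curve Shortening Flow (GCSF)} equation
\begin{equation}\tag{GCSF}
\pd_t u = \pd_x[\tan^{-1}(\pd_x u)].
\end{equation}
Ecker \& Huisken \cite{EH} solved it from locally Lipschitz data, and Chou \& Kwong \cite{CK} from $\mathrm{L}^p_{\mathrm{loc}}$ data with $p>1$. Sobnack \& Topping \cite{ST1} reached $\mathrm{L}^1$ data, and Sobnack \cite{So} non-atomic Radon measures. Building on the initial traces of \cite{CK}, Sobnack also showed that a flow has such a measure as its trace if it is \emph{dominated}, meaning that $|u|$ is bounded by a non-negative GCSF. He left open whether the trace determines the flow, even in $\mathrm{L}^1_{\mathrm{loc}}$, and whether every flow is dominated. The model for these questions is the two-dimensional Ricci Flow, where Topping \& Yin \cite{TY1, TY2} and Peachey \& Topping \cite{PT} established a one-to-one correspondence between flows and initial data.

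We prove such a correspondence for the CSF, both for entire graphs and for loops. The case of loops, where there is no preferred line to graph over, is the main one.

\subsection{A substitute for the trapped area}

The principle of \emph{delayed parabolic regularity} of \cite{ST1} predicts that if two disjoint curves trap an area $A$, then the flow of either one controls the flow of the other after the \emph{magic time} $A/\pi$. Instances for graphs and for curves with radial ends are proved in \cite{ST1, So, ST2}. However, two approximations to the same rough datum may cross very often, and the area between them need not be small. We need a quantity which allows areas on opposite sides to cancel.

Loops are unparametrised and oriented anticlockwise. A loop $\alpha$ has length $\Len(\alpha)$ and encloses an open region $\Omega_\alpha$ of area $\A(\alpha)$. Suppose that the loops $\alpha$ and $\beta$ are transverse and have $n$ crossings. A \emph{face} is a component of $\R^2 \setminus (\alpha\cup\beta)$, and a \emph{lune} is a bounded face with exactly two corners. A \emph{weight} assigns a real number $a_f$ to each bounded face $f$.

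A lune $D$ has two \emph{side faces} $g_1, g_2$ across its edges, and two \emph{end faces} $f_1, f_2$ opposite its corners. If $n \geq 4$, we \emph{cancel} $D$ by pushing $\alpha$ across it, as in Fig.~\ref{fig:cancel}. This removes two crossings and merges the end faces. Each side face $g_i$ receives the weight $a_{g_i}+a_D$, and the merged face receives the weight $a_{f_1}+a_{f_2}-a_D$. Other weights are unchanged, and the unbounded face never carries a weight.

\begin{figure}[h]
\centering
\begin{tikzpicture}
\draw (-2.6,0) -- (2.6,0) node[right]{$\beta$};
\draw[very thick] plot[smooth] coordinates {(-2.6,-1) (-1.6,-0.8) (-0.6,0.55) (0,0.8) (0.6,0.55) (1.6,-0.8) (2.6,-1)};
\node[right] at (2.6,-1) {$\alpha$};
\node at (0,0.35) {$D$};
\node at (0,1.2) {$g_1$};
\node at (0,-0.6) {$g_2$};
\node at (-2.1,-0.45) {$f_1$};
\node at (2.1,-0.45) {$f_2$};
\draw[->] (3.5,0) -- (4.4,0);
\draw (4.9,0) -- (10.1,0) node[right]{$\beta$};
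\draw[very thick] (4.9,-1) -- (10.1,-1) node[right]{$\alpha$};
\node at (7.5,0.5) {$a_{g_1}+a_D$};
\node at (7.5,-0.5) {$a_{f_1}+a_{f_2}-a_D$};
\node at (7.5,-1.5) {$a_{g_2}+a_D$};
\end{tikzpicture}
\caption{Cancelling a lune.}\label{fig:cancel}
\end{figure}

\begin{defn}[Spectral distance]\label{defn:dS}
Let $\alpha, \beta$ be transverse loops. If they cross, weight each bounded face by its area, and repeatedly cancel a lune of least weight until two crossings remain. Let $x$ be the final weight of the face inside $\alpha$ only, and $y$ that of the face inside $\beta$ only. If the loops do not cross, let $x = |\Omega_\alpha\setminus\Omega_\beta|$ and $y = |\Omega_\beta\setminus\Omega_\alpha|$. In both cases, set
\[
\dS(\alpha,\beta) := \max\{x,y\}.
\]
\end{defn}

For nested loops, $\dS$ is the trapped area. For polar graphs $\rho_1, \rho_2$, the lunes form a cyclic chain, and one checks directly that $\dS$ is the largest value of $|\int_I \frac12(\rho_1^2-\rho_2^2)\dd\theta|$ over arcs $I \subseteq \mathbb{S}^1$.

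The definition is modelled on Viterbo's spectral distance between Lagrangian submanifolds \cite{Vi}. Deletion of lunes was used to estimate Hofer's metric by Khanevsky \cite{Kh}, and by Dietzsch \cite{Di}, who related it to the Floer barcode. No Floer theory is needed here.

Let $\J$ be the set of loops together with the empty curve $\emptyset$. The latter has area and length zero, and we put $\dS(\emptyset,\alpha) = \dS(\alpha,\emptyset) := \A(\alpha)$.

\begin{prop}[Basic properties of $\dS$]\label{prop:basic}
The number $\dS(\alpha,\beta)$ does not depend on the choices in Definition \ref{defn:dS}, and extends uniquely to all pairs of loops so as to be continuous under smooth convergence. On $\J\times\J$ it is symmetric, vanishes exactly on the diagonal, and satisfies
\begin{equation}\label{triangle}
|\dS(\alpha,\gamma)-\dS(\beta,\gamma)| \leq 3\,\dS(\alpha,\beta).
\end{equation}
\end{prop}

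Thus the metric $\sup_\gamma|\dS(\alpha,\gamma)-\dS(\beta,\gamma)|$ lies between $\dS$ and $3\dS$, and has the same Cauchy sequences as $\dS$. We write $\widehat{\J}$ for the completion, to which $\dS$ extends continuously. Completions of this kind were introduced in symplectic topology by Humili\`ere \cite{Hu}.

\subsection{Main results}

For $\alpha\in\J$, let $\alpha(t)$ be its evolution under the CSF, with $\alpha(t) := \emptyset$ for $t \geq \A(\alpha)/2\pi$. A \emph{closed flow} is a CSF of loops $(0,T)\ni t\mapsto\gamma(t)$ which becomes extinct at time $T$, continued by $\emptyset$. We allow $T=0$, and assume nothing as $t\searrow0$. Closed flows $\gamma_j$ \emph{converge} to $\gamma$ if $T_j\to T$ and $\gamma_j(t)\to\gamma(t)$ smoothly for each $t\in(0,T)$.

\begin{thm}[Correspondence for closed flows]\label{thm:main}\leavevmode
\begin{enumerate}[(i)]
\item Every closed flow $\gamma$ has an \emph{initial trace} $\tr\gamma := \lim_{t\searrow0}\gamma(t)$ in $\widehat{\J}$.
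\item Every point of $\widehat{\J}$ is the initial trace of exactly one closed flow.
\item A sequence of closed flows converges to $\gamma$ if and only if their traces converge to $\tr\gamma$.
\item For any closed flows $\gamma,\gamma'$ and any $t>0$,
\begin{equation}\label{twosided}
\dS(\tr\gamma,\tr\gamma')-2\pi t \;\leq\; \dS(\gamma(t),\gamma'(t)) \;\leq\; \dS(\tr\gamma,\tr\gamma').
\end{equation}
\end{enumerate}
\end{thm}

One consequence does not mention the completion at all: \emph{the flows of a sequence of loops converge to a closed flow if and only if the loops are $\dS$--Cauchy}. This criterion involves only areas and the pattern of crossings, so it is invariant under all area-preserving diffeomorphisms of the plane, although the CSF is not. It holds for any increasing or decreasing nested sequence of bounded area. It also holds for polar graphs whose measures $\frac12\rho^2\dd\theta$ converge weakly to a non-atomic measure, and distinct limit measures give distinct flows.

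Existence in Theorem \ref{thm:main} comes from the following \emph{a priori} estimate.

\begin{thm}[Delayed length estimate]\label{thm:length}
Let $\alpha,\beta\in\J$ and $\delta := \dS(\alpha,\beta)$. Then
\begin{equation}\label{lengthint}
\int_{t+\delta}^\infty\Len(\beta(t'))\dd t' \leq \int_t^\infty\Len(\alpha(t'))\dd t'
\end{equation}
for all $t\geq0$. In particular, for all $t>\delta$,
\begin{equation}\label{lengthpt}
\Len(\beta(t)) \leq \frac{\A(\alpha)\,\Len(\alpha)}{2\pi(t-\delta)}.
\end{equation}
\end{thm}

The length and diameter of $\beta$ do not enter, nor does the number of crossings. Bounds on the curvature and all its derivatives follow in Corollary \ref{cor:smooth}. We do not claim that the delay $\delta$ is optimal; the examples of \cite{ST1} suggest $\delta/\pi$.

For graphs, the space of initial traces can be written down directly.

\begin{thm}[Correspondence for entire graphical flows]\label{thm:graph}\leavevmode
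\begin{enumerate}[(i)]
\item For every GCSF $u$ on $\R\times(0,T)$ there is a continuous $w_0:\R\to\R$, unique up to a constant, such that $u(t)\to\pd_xw_0$ as distributions when $t\searrow0$.
\item For every continuous $w_0$ and every $T\in(0,\infty]$, there is exactly one such GCSF.
\item The GCSF with $T=\infty$ is dominated if and only if $w_0$ has locally bounded variation.
\end{enumerate}
\end{thm}

Hence the flows which start from $\mathrm{L}^1_{\mathrm{loc}}$ functions or non-atomic measures are unique, and not every GCSF is dominated. Theorem \ref{thm:graph} is much easier than Theorem \ref{thm:main}. Once the flow is written in terms of a potential, its uniqueness part is the one-dimensional case of a theorem of Chen \& Pang \cite{CP}. Curves which are neither closed nor graphical are not treated here.

The proof of Theorem \ref{thm:main} uses a second distance $\dH\geq\dS$, of Hofer type, and each distance has a property that we need. The distance $\dS$ decreases along the flow at rate at most $2\pi$, which produces initial traces. The distance $\dH$ is defined by paths of loops, along which we can integrate a Harnack inequality for length (\S\ref{SEC:length}). The two are linked in \S\ref{SEC:magic}: after the magic time $\dS/\pi$, the larger distance is bounded by the \emph{initial} value of the smaller. The combinatorics behind this link is in \S\ref{SEC:diag}, and the correspondences are proved in \S\S\ref{SEC:closed}--\ref{SEC:graph}. Standard facts are collected in App.~\ref{app}.

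\section{Weighted diagrams}\label{SEC:diag}

This section does not involve the CSF. We construct a family of functions of two loops which interpolates between $\dH$ and $\dS$.

\subsection{Cancelling lunes}

A \emph{diagram} is a transverse pair $\D=(\alpha,\beta)$ of loops with $n\geq2$ crossings. An \emph{isomorphism} is an orientation-preserving diffeomorphism of $\R^2$ carrying one pair to another. All diagrams with $n=2$ are isomorphic. We write their weights as $(x,y,z)$, with $x,y$ as in Definition \ref{defn:dS} and $z$ the weight of the face inside both loops.

Each face has one of four \emph{types}, according to which loops it lies inside, and all four types meet at every crossing. By Euler's formula there are $n+2$ faces. If $f$ has $n_f$ corners, put
\[
e_f := 2-\frac{n_f}{2}.
\]
Then $e_f=1$ if $n_f=2$, and $e_f\leq0$ otherwise. These numbers sum to $4$, so every diagram has a lune. We regard $e$ as a weight.

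If $n\geq4$, write $\D/D$ for the diagram obtained by cancelling the lune $D$, and $R_D$ for the linear map on weights in Fig.~\ref{fig:cancel}. Since $\D/D$ has two fewer faces than $\D$, the two end faces of $D$ are distinct.

We next define a norm on weights. Let $c$ assign a real number to each edge of $\alpha\cup\beta$. Define a weight $\pd c$ by letting $(\pd c)_f$ be the sum of $\pm c(E)$ over the edges $E$ of $f$, with the plus sign when $f$ lies to the left of $E$. Every weight has this form, because the plane is contractible. Let $\|c\|_\alpha$ be the largest value of $|\sum_{E\subseteq I}c(E)|$, where $I$ is a union of consecutive edges of $\alpha$, possibly all of $\alpha$. Define $\|c\|_\beta$ likewise, and set
\[
\|a\| := \min\{\|c\|_\alpha+\|c\|_\beta \,:\, \pd c=a\}.
\]

\begin{lem}\label{lem:cancel}
Let $D$ be a lune of a diagram $\D$ with $n\geq4$, and let $a$ be a weight.
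\begin{enumerate}[(i)]
\item We have $R_De=e$. If $a\geq0$ and $a_D=0$, then $R_Da\geq0$.
\item We have $\|R_Da\|\leq\|a\|$, and $R_D$ preserves the total weight inside each loop.
\item Let $D'\neq D$ be a lune with $a_{D'}=a_D$. Then at least one of the following holds. Either $(\D/D,R_Da)$ and $(\D/D',R_{D'}a)$ are isomorphic; or $n\geq6$, each of $D,D'$ remains a lune of the same weight when the other is cancelled, and cancelling both gives isomorphic results in either order.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Each side face loses two corners, and the merged face has $n_{f_1}+n_{f_2}-2$ corners. This gives $R_De=e$. The second claim is clear.

(ii) Cancellation joins three consecutive edges of each loop into one. Given $c$, define $c'$ on $\D/D$ by adding the three values. Viewed as chains in $\D$, the oriented boundaries of the three new faces are $\pd g_1+\pd D$, $\pd g_2+\pd D$ and $\pd f_1+\pd f_2-\pd D$; see Fig.~\ref{fig:cancel}. Hence $R_D\pd c=\pd c'$. Clearly $\|c'\|_\alpha\leq\|c\|_\alpha$ and $\|c'\|_\beta\leq\|c\|_\beta$. The total of $\pd c$ inside a loop is the sum of $c$ along that loop, which is the same for $c'$.

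(iii) By (i) we may subtract $a_De$, and so assume $a_D=a_{D'}=0$. Each cancellation then just adds the weights of the two faces that merge. If $n=4$, either result has two crossings, and its three weights are the totals of $a$ over the corresponding types. So the results agree.

Let $n\geq6$. The two lunes cannot share both corners, since then one of the loops would consist of only two edges. If they share one corner, they are opposite there, and their three corners are consecutive on both loops. Either cancellation replaces these three crossings by one, inside a disc around $\overline D\cup\overline{D'}$, and leaves the weights of all other faces unchanged. If they share no corner, the cancellations take place in disjoint discs and commute.
\end{proof}

\subsection{Admissible functions}

\begin{defn}[Admissible function]
An isomorphism-invariant function $F(\D,a)$, defined for all diagrams and all weights $a\geq0$, is \emph{admissible} if:
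\begin{enumerate}[({A}1)]
\item $F(\D,a)=\max\{x,y\}$ when $n=2$;
\item $|F(\D,a)-F(\D,a')|\leq\|a-a'\|$;
\item $F(\D,a)=F(\D/D,R_Da)$ when $n\geq4$ and $D$ is a lune with $a_D=0$.
\end{enumerate}
\end{defn}

Let $\mu(a)$ be the least weight of a lune. For $\tau\in\R\cup\{\infty\}$, consider the convex set
\[
W_\tau(\D) := \{a \,:\, a\geq\sigma e \text{ for some real } \sigma\leq\tau\}.
\]
Since $e=1$ on lunes and $e\leq0$ on the other bounded faces,
\begin{equation}\label{slide}
a\geq\sigma e \quad\Longrightarrow\quad \mu(a)\geq\sigma \ \text{ and } \ a\geq\sigma'e \text{ for all } \sigma'\in[\sigma,\mu(a)].
\end{equation}
Given an admissible $F$, define $F_\tau$ on $W_\tau(\D)$ recursively by
\begin{equation}\label{recursion}
F_\tau(\D,a) :=
\begin{cases}
\max\{x,y\} & \text{if } n=2,\\
\tau+F(\D,a-\tau e) & \text{if } n\geq4 \text{ and } \mu(a)\geq\tau,\\
F_\tau(\D/D,R_Da) & \text{if } n\geq4 \text{ and } D \text{ is a lune with } a_D=\mu(a)\leq\tau.
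\end{cases}
\end{equation}
When $\tau=\infty$ the middle case never occurs, so no $F$ is needed. We call the resulting function $S$. It is the rule of Definition \ref{defn:dS}.

\begin{lem}[Interpolation]\label{lem:interp}
The functions $F_\tau$, including $S$, are well defined and $1$--Lipschitz on $W_\tau(\D)$. They are admissible when $\tau\geq0$, and
\begin{equation}\label{shift}
F_{\tau+\sigma}(\D,a+\sigma e)=F_\tau(\D,a)+\sigma \qquad\text{for all } \sigma\in\R.
\end{equation}
If $a\geq0$, then $F_0(\D,a)=F(\D,a)$, and $F_\tau(\D,a)=S(\D,a)$ whenever $\tau\geq S(\D,a)$.
\end{lem}

\begin{proof}
We use induction on $n$. For $n=2$, each face has one edge on each loop, so $|x|,|y|\leq\|a\|$. Also $e=(1,1,1)$. All the claims follow. Now let $n\geq4$ and $\mu=\mu(a)$.

\emph{The recursion makes sense.} In the middle case of \eqref{recursion}, we have $a-\tau e\geq0$ by \eqref{slide}. In the last case $a-\mu e\geq0$, so Lemma \ref{lem:cancel}(i) gives
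\begin{equation}\label{after}
R_Da\geq\mu e,
\end{equation}
and hence $R_Da\in W_\tau(\D/D)$.

\emph{The choices do not matter.} If $\mu=\tau$, then \eqref{after}, (A1) and (A3) give
\[
F_\tau(\D/D,R_Da)=\tau+F(\D/D,R_D(a-\tau e))=\tau+F(\D,a-\tau e),
\]
so the last two cases agree. If two lunes $D,D'$ both have weight $\mu\leq\tau$, apply Lemma \ref{lem:cancel}(iii). In its first alternative there is nothing to prove. In its second, \eqref{after} shows that after cancelling either lune, the other still has least weight. By induction we may cancel it next, and the two results agree.

\emph{Admissibility.} The convex set $W_\tau(\D)$ is covered by the finitely many relatively closed convex subsets $\{\mu\geq\tau\}$ and $\{a_D=\mu\leq\tau\}$. On the first, $F_\tau$ is $1$--Lipschitz by (A2). On the others it is $1$--Lipschitz by induction and Lemma \ref{lem:cancel}(ii). Subdividing line segments gives the bound on all of $W_\tau(\D)$. For $\tau\geq0$, properties (A1) and (A3) are part of \eqref{recursion}.

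\emph{The identities.} Equation \eqref{shift} follows by induction from $R_De=e$ and $\mu(a+\sigma e)=\mu(a)+\sigma$. The identity $F_0=F$ is immediate. Finally, \eqref{slide}, \eqref{after} and induction show that $a\geq\sigma e$ implies $S(\D,a)\geq\sigma$. In particular $S(\D,a)\geq\mu(a)$. So if $\tau\geq S(\D,a)$, the last case of \eqref{recursion} applies at every step until $n=2$, and $F_\tau=S$.
\end{proof}

\subsection{The Hofer distance}

For a smooth path $(\gamma_r)_{r\in[0,1]}$ of loops with normal velocity $V$, put
\begin{equation}\label{speed}
N(r) := \sup_I\left|\int_IV\dd s\right|,
\end{equation}
where $I$ runs over the sub-arcs of $\gamma_r$, including the whole loop. The \emph{Hofer distance} $\dH(\alpha,\beta)$ is the infimum of $\int_0^1N\dd r$ over all paths from $\alpha$ to $\beta$. This is a variant of the distance of Hofer \cite{Ho} and Chekanov \cite{Ch}, in which the enclosed area may change.

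The function $\dH$ is symmetric, satisfies the triangle inequality, and is continuous under smooth convergence. If $V$ has one sign, the length of the path is the area swept out. Shrinking $\alpha$ to a tiny circle, translating it, and expanding it to $\beta$ therefore shows that $\dH(\alpha,\beta)\leq\A(\alpha)+\A(\beta)$.

An admissible $F$ gives a function $F(\alpha,\beta)$ of transverse pairs of loops. If they cross, we use the areas of the faces as weights. If not, we set $F(\alpha,\beta):=\max\{|\Omega_\alpha\setminus\Omega_\beta|,|\Omega_\beta\setminus\Omega_\alpha|\}$. By (A1), the latter formula also holds when $n=2$.

\begin{lem}[Stability]\label{lem:stable}
If $F$ is admissible, then $F(\alpha,\beta)$ extends uniquely to all pairs of loops so that
\begin{equation}\label{stable}
|F(\alpha,\beta)-F(\alpha',\beta')|\leq\dH(\alpha,\alpha')+\dH(\beta,\beta').
\end{equation}
Moreover, $F(\alpha,\beta)\leq\dH(\alpha,\beta)$.
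\end{lem}

\begin{proof}
Let $(\alpha_r)$ be a path whose ends are transverse to $\beta$. After an arbitrarily small smooth perturbation, $\alpha_r$ is transverse to $\beta$ except at finitely many $r$, at each of which a single lune is born or dies at a quadratic tangency. The function $r\mapsto F(\alpha_r,\beta)$ is continuous at these values, by (A2) and (A3), or by the common formula for $n\leq2$.

Between these values, if the loops cross, the areas satisfy $\pd_ra=\pd c$, where $c(E)$ is the outward flux of the path through $E$ if $E\subset\alpha_r$, and is zero if $E\subset\beta$. So $\|\pd_ra\|\leq N(r)$, and $F$ changes at rate at most $N(r)$. The same rate bound is clear if the loops do not cross. Thus $|F(\alpha,\beta)-F(\alpha',\beta)|\leq\dH(\alpha,\alpha')$ for transverse pairs, and likewise in the second variable.

To vary both loops, pass through a small perturbation of $\alpha'$ which is transverse to both $\beta$ and $\beta'$. This gives \eqref{stable} for transverse pairs, and these are dense. Approximation by nested pairs gives $F(\alpha,\alpha)=0$, and the last claim follows.
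\end{proof}

Taking $F=S$, we see that $\dS$ is well defined and extends continuously to all pairs of loops. It is symmetric, since pushing either loop across a lune gives isomorphic diagrams. The final weights in Definition \ref{defn:dS} are non-negative by \eqref{after}, and $x-y=\A(\alpha)-\A(\beta)$ by Lemma \ref{lem:cancel}(ii). Therefore
\begin{gather}
|\A(\alpha)-\A(\beta)|\leq\dS(\alpha,\beta)\leq\dH(\alpha,\beta)\leq\A(\alpha)+\A(\beta),\label{sandwich}\\
|\dS(\alpha,\gamma)-\dS(\beta,\gamma)|\leq\dH(\alpha,\beta).\label{SHlip}
\end{gather}
We set $\dH(\emptyset,\alpha)=\dH(\alpha,\emptyset):=\A(\alpha)$. Then \eqref{sandwich} holds on all of $\J$, and it implies the cases of \eqref{SHlip} which involve $\emptyset$.

\begin{prop}[The Hofer distance is admissible]\label{prop:H}
There is an admissible function $H$ with $H(\alpha,\beta)=\dH(\alpha,\beta)$ for all loops $\alpha,\beta$.
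\end{prop}

\begin{proof}
Consider positive area forms $\omega$ which are Euclidean outside a compact set. Measuring the flux in \eqref{speed} with $\omega$ gives a distance $\dH^\omega$.

\begin{enumerate}[1.]
\item Fix a diagram $(\alpha,\beta)$. Let $\omega_0,\omega_1$ give its bounded faces the areas $a^0,a^1$. We claim that
\begin{equation}\label{moser}
|\dH^{\omega_1}(\alpha,\beta)-\dH^{\omega_0}(\alpha,\beta)|\leq\|a^1-a^0\|.
\end{equation}
Write $a^1-a^0=\pd c$, and $\omega_1-\omega_0=\mathrm{d}\lambda$ with $\lambda$ bounded. By Stokes' Theorem, the function $E\mapsto\int_E\lambda-c(E)$ sums to zero around every bounded face, so it is the coboundary of a function on the crossings. After adding the differential of a compactly supported function to $\lambda$, we may thus assume that $\int_E\lambda=c(E)$ for every edge. A further such modification, supported near the interiors of the edges, makes the primitive of $\lambda$ along each edge uniformly as close as we like to a linear function. Given $\eps>0$, we can therefore arrange that $|\int_I\lambda|\leq\|c\|_\alpha+\eps$ for \emph{every} sub-arc $I\subseteq\alpha$, and likewise for $\beta$.

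Now use Moser's argument. Put $\omega_r=\omega_0+r\,\mathrm{d}\lambda$, and define the bounded vector field $X_r$ by $\omega_r(X_r,\cdot)=-\lambda$. Let $\psi_r$ be the inverse of its time-$r$ flow map, so that $\psi_r^*\omega_0=\omega_r$. The $\omega_0$--flux of the path $\psi_r(\alpha)$ through $\psi_r(I)$ is $\int_I\lambda$. Hence $\dH^{\omega_0}(\alpha,\psi_1\alpha)\leq\|c\|_\alpha+\eps$, and likewise for $\beta$. Since $\dH^{\omega_1}(\alpha,\beta)=\dH^{\omega_0}(\psi_1\alpha,\psi_1\beta)$, we obtain \eqref{moser}.

\item For $a>0$, set $H(\D,a):=\dH^\omega(\alpha,\beta)$, where $\omega$ is any form giving the faces the areas $a$. By \eqref{moser}, this does not depend on $\omega$, and it extends to $a\geq0$ so as to satisfy (A2). It is isomorphism-invariant, since an isomorphism can be altered outside a large disc so as to have compact support.

A lune $D$ can be cancelled by a path which moves $\alpha$ to one side and sweeps out area at most $2a_D$. The new areas differ from $R_Da$ by $O(a_D)$. Letting $a_D\to0$ and using (A2) gives (A3).

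\item Let $n=2$. Every positive triple $(x,y,z)$ is the triple of Euclidean areas of some pair of loops, so $H\geq\max\{x,y\}$ by \eqref{sandwich}. For the reverse inequality, pushing $\alpha$ inside $\beta$ and then expanding it to $\beta$ shows that $H(x,y,z)\leq3x+y$. So $H$ vanishes when $x=y=0$. Let $c$ equal $x$ on the edge of $\alpha$ outside $\beta$, equal $-y$ on the other edge of $\alpha$, and vanish on $\beta$. Then $\pd c=(x,y,-y)$, and (A2) gives
\[
H(x,y,z)\leq H(0,0,z+y)+\|c\|_\alpha=\max\{x,y\}.
\]
This is (A1).
\end{enumerate}
Finally, $H(\alpha,\beta)=\dH(\alpha,\beta)$ on diagrams by construction. Diagrams are $\dH$--dense among pairs of loops, because disjoint loops can be made to cross by pushing out a thin finger. So the identity holds for all pairs by \eqref{stable}.
\end{proof}

\section{The two distances along the flow}\label{SEC:magic}

We now let the loops move. Up to an error which is bounded in our norm, however many crossings there are, the CSF moves the areas of the faces with velocity $-\pi e$.

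\begin{lem}\label{lem:GB}
While $\alpha(t)$ and $\beta(t)$ form a diagram, the areas $a(t)$ of its bounded faces satisfy
\[
\|\pd_ta+\pi e\|\leq\pi.
\]
\end{lem}

\begin{proof}
Put $\epsilon_f=1$ if $f$ lies inside exactly one loop, and $\epsilon_f=-1$ otherwise. At a crossing $p$, the two faces with $\epsilon_f=1$ have the same angle $\vartheta_p\in(0,\pi)$, and the other two have angle $\pi-\vartheta_p$. Let $b_p:=\frac\pi2-\vartheta_p$. The exterior angle of $f$ at $p$ is then $\frac\pi2+\epsilon_fb_p$. A face loses area at a rate equal to the total curvature of its edges, so by the Gauss--Bonnet Theorem,
\[
\pd_ta_f=-2\pi+\sum_{p\in\pd f}\left(\frac\pi2+\epsilon_fb_p\right)=-\pi e_f+\epsilon_f\sum_{p\in\pd f}b_p.
\]
For an edge $E$ of $\alpha(t)$ with ends $p,q$, let $c(E)=b_p+b_q$ if $E$ lies outside $\beta(t)$, and $c(E)=-(b_p+b_q)$ if it lies inside. Let $c=0$ on $\beta(t)$. Each corner of $f$ is an end of exactly one of its edges on $\alpha(t)$, so $\pd_ta+\pi e=\pd c$. The signs alternate along $\alpha(t)$, so sums of $c$ over consecutive edges telescope. Hence $\|c\|_\alpha\leq2\max|b_p|\leq\pi$.
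\end{proof}

\begin{thm}[Delayed spectral-to-Hofer estimate]\label{thm:magic}
Let $\alpha,\beta\in\J$. For all $t\geq0$,
\begin{equation}\label{Sflow}
\dS(\alpha,\beta)-2\pi t\leq\dS(\alpha(t),\beta(t))\leq\dS(\alpha,\beta).
\end{equation}
For all $t\geq t_\star:=\dS(\alpha,\beta)/\pi$,
\begin{equation}\label{StoH}
\dH(\alpha(t),\beta(t))\leq\dS(\alpha,\beta).
\end{equation}
\end{thm}

\begin{proof}
First let $\alpha,\beta$ be transverse loops, and let $T$ be the earlier extinction time. Apply Lemma \ref{lem:interp} to the function $H$ of Proposition \ref{prop:H}. For $\tau\in[0,\infty]$, consider
\[
\Phi(t):=H_{\tau-\pi t}(\alpha(t),\beta(t)),\qquad 0\leq t<T,\quad\pi t\leq\tau.
\]
By Theorem \ref{thm:ang}, the loops are transverse except at finitely many times. On an interval between such times on which they cross, the diagram $\D$ is constant up to isotopy, and \eqref{shift} gives
\[
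\Phi(t)=H_\tau(\D,a(t)+\pi te)-\pi t.
\]
The first term is $\pi$--Lipschitz in $t$, by Lemmas \ref{lem:interp} and \ref{lem:GB}. So $\Phi$ is Lipschitz there, and almost everywhere
\begin{equation}\label{rate}
-2\pi\leq\Phi'\leq0.
\end{equation}
If the loops do not cross, then $\Phi'=0$ when they are nested and $\Phi'=-2\pi$ otherwise, so \eqref{rate} still holds.

The function $\Phi$ is also continuous at a time $t_0$ of tangency. Indeed, on each side of $t_0$ the diagram (if there is one) is fixed. So by \eqref{shift} and the Lipschitz bound, replacing $H_{\tau-\pi t}$ by $H_{\tau-\pi t_0}$ changes $\Phi(t)$ by at most $\pi(1+\|e\|)|t-t_0|$. After this replacement, continuity follows from \eqref{stable}.

We may therefore integrate \eqref{rate}. The choice $\tau=\infty$ gives \eqref{Sflow} for $t<T$. If $t_\star\leq t_1<T$, choose $\tau=\pi t_1\geq\dS(\alpha,\beta)$. The last statement of Lemma \ref{lem:interp} then gives
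\[
\dH(\alpha(t_1),\beta(t_1))=\Phi(t_1)\leq\Phi(0)=H_\tau(\alpha,\beta)=\dS(\alpha,\beta).
\]

For arbitrary loops and $t<T$, both estimates follow by approximation and Theorem \ref{thm:ggh}, using continuity in time to reach $t=t_\star$. Finally, suppose that $\alpha$ becomes extinct first, or is empty. For $t\geq T$ both distances equal $\A(\beta(t))$, which decreases at rate at most $2\pi$. By \eqref{sandwich} there is no jump at $t=T$. So the estimates hold for all time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:basic}]
Only \eqref{triangle} and non-degeneracy remain. With $t=\dS(\alpha,\beta)/\pi$, Theorem \ref{thm:magic} and \eqref{SHlip} give
\begin{align*}
\dS(\beta,\gamma)&\leq2\pi t+\dS(\beta(t),\gamma(t))\\
&\leq2\pi t+\dH(\alpha(t),\beta(t))+\dS(\alpha(t),\gamma(t))\leq3\,\dS(\alpha,\beta)+\dS(\alpha,\gamma).
\end{align*}
Now suppose that $\dS(\alpha,\beta)=0$, so that $\A(\alpha)=\A(\beta)$. If $\alpha\neq\beta$, there is a small circle $\gamma$ bounding a closed disc in $\Omega_\alpha\setminus\overline{\Omega_\beta}$. Then $\dS(\alpha,\gamma)=\A(\alpha)-\A(\gamma)$ while $\dS(\beta,\gamma)=\A(\beta)$, which contradicts \eqref{triangle}.
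\end{proof}

\section{The delayed length estimate}\label{SEC:length}

We next convert a bound on $\dH$ into a bound on length. The quantity to follow is
\[
\PP(\alpha,t):=\int_t^\infty\Len(\alpha(t'))\dd t',
\]
because its derivative along a path of initial loops is controlled by its own time derivative.

\begin{thm}[Harnack inequality on the space of loops]\label{thm:harnack}
For all $\alpha,\beta\in\J$ and $t\geq0$,
\[
\PP\left(\beta,\,t+\tfrac23\dH(\alpha,\beta)\right)\leq\PP(\alpha,t).
\]
\end{thm}

\begin{proof}
If either curve is empty, the left-hand side vanishes. Otherwise, take a smooth path $(\gamma_r)$ from $\alpha$ to $\beta$, with speed $N(r)$ as in \eqref{speed}. Evolve every $\gamma_r$ by the CSF until its extinction time $T(r)$, parametrising over $\R/2\pi\mathbb{Z}$ so that the motion in time is normal. Let $\kappa$ be the curvature, and $V$ the inward normal component of $\pd_r\gamma_r(t)$. The standard evolution equations and the linearised CSF read
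\begin{equation}\label{evol}
\pd_t(\mathrm{d}s)=-\kappa^2\dd s,\qquad\pd_r\Len=-\int\kappa V\dd s,\qquad\pd_tV=\pd_s^2V+\kappa^2V.
\end{equation}
In the first two steps we fix $r$, and write $N=N(r)$ and $T=T(r)$.

\begin{enumerate}[1.]
\item \emph{The flux through any arc stays bounded by $N$.} By \eqref{evol}, $\pd_t(V\dd s)=\pd_s^2V\dd s$. So $m:=\int V\dd s$ is constant in time, and $|m|\leq N$. For parameters $p\leq q\leq p+2\pi$, the function $Z(p,q,t):=\int_p^qV\dd s$ satisfies
\[
\pd_tZ=\pd_{s_p}^2Z+\pd_{s_q}^2Z.
\]
Modulo periodicity, its spatial domain is a compact annulus, on whose boundary circles $Z$ equals $0$ and $m$. The Maximum Principle gives $|Z|\leq N$ for all $t<T$.

\item \emph{An energy estimate for $V$.} At each time, let $g$ be the function of mean zero with $\pd_sg=V-m/\Len$. If an arc $I$ has length $\ell\Len$ and complementary arc $I'$, the increment of $g$ along $I$ is
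\[
(1-\ell)\int_IV\dd s-\ell\int_{I'}V\dd s.
\]
Hence $\osc g\leq N$. Differentiating $\pd_sg\dd s$ in time gives
\[
\pd_tg=\pd_s^2g+h,\qquad\text{where}\quad\pd_sh=\frac m\Len\left(\kappa^2-\frac1\Len\int\kappa^2\dd s\right).
\]
In particular $\osc h\leq N\Len^{-1}\int\kappa^2\dd s$. The standard deviation of a function is at most half its oscillation, so
\[
\int g^2\dd s\leq\frac{N^2}4\Len\qquad\text{and}\qquad\int gh\dd s\leq\frac{N^2}4\int\kappa^2\dd s.
\]
Therefore
\[
\frac{\mathrm{d}}{\mathrm{d}t}\int g^2\dd s\leq-2\int(\pd_sg)^2\dd s+\frac{N^2}2\int\kappa^2\dd s.
\]
Write $\iint$ for integration over the evolving loop during $[t,T)$, and $\Len(t)$ for its length at time $t$. Since $\iint\kappa^2\leq\Len(t)$, we get $\iint(\pd_sg)^2\leq\frac38N^2\Len(t)$.

Now $\int V^2\dd s=\int(\pd_sg)^2\dd s+m^2/\Len$. Also $4\pi^2\leq\Len\int\kappa^2\dd s$, because $\int\kappa\dd s=2\pi$. Thus
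\[
\iint V^2\leq\left(\frac38+\frac1{4\pi^2}\right)N^2\Len(t)\leq\frac49N^2\Len(t),
\]
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{key}
\iint|\kappa V|\leq\frac23N\Len(t).
\end{equation}

\item \emph{Integration along the path.} Put $\sigma(r):=t+\frac23\int_0^rN$. For small $\eps>0$, let
\[
Q_\eps(r):=\int_{\sigma(r)}^{T(r)-\eps}\Len(\gamma_r(t'))\dd t'
\]
when $\sigma(r)<T(r)-\eps$, and $Q_\eps(r):=0$ otherwise. This function is Lipschitz. Where it is positive, the lower limit contributes $-\frac23N(r)\Len(\gamma_r(\sigma(r)))$ to its derivative. By \eqref{evol} and \eqref{key}, this absorbs the contribution of the integrand. Hence, almost everywhere,
\[
Q_\eps'(r)\leq|T'(r)|\,\Len(\gamma_r(T(r)-\eps)).
\]
The right-hand side is uniformly bounded, and tends to zero as $\eps\searrow0$ by Theorem \ref{thm:ggh}. Integrating in $r$ and letting $\eps\searrow0$, we find that $\PP(\beta,\sigma(1))\leq\PP(\alpha,t)$. It remains to take the infimum over paths.\qedhere
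\end{enumerate}
\end{proof}

\begin{rem}[Link to the Harnack quantity of \cite{ST2}]
If the path consists of dilations of one loop, then $Z$ is a multiple of the Harnack quantity of Sobnack \& Topping \cite{ST2}, which they relate to work of Neves \cite{Ne}. Step 1 is their two-point maximum principle, applied to an arbitrary variation.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Let $t_\star=\delta/\pi$. By \eqref{StoH}, $\dH(\alpha(t_\star),\beta(t_\star))\leq\delta$. Since $\frac1\pi+\frac23<1$, Theorem \ref{thm:harnack} applied to $\alpha(t_\star)$ and $\beta(t_\star)$ gives
\[
\PP(\beta,t+\delta)\leq\PP\left(\beta,t_\star+t+\tfrac23\delta\right)\leq\PP(\alpha,t_\star+t)\leq\PP(\alpha,t).
\]
This is \eqref{lengthint}. As length decreases along the flow, for $t>\delta$ we have
\[
(t-\delta)\Len(\beta(t))\leq\PP(\beta,\delta)\leq\PP(\alpha,0)\leq\frac{\A(\alpha)}{2\pi}\Len(\alpha).\qedhere
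\]
\end{proof}

\section{The correspondence for closed flows}\label{SEC:closed}

We first pass from length bounds to smooth compactness, and then prove Theorem \ref{thm:main}.

\subsection{From length to curvature}

The next lemma is of a standard kind, and we include the proof for completeness.

\begin{lem}\label{lem:compact}
Let $(\beta_j)$ be loops in a fixed bounded set, with $\Len(\beta_j)\leq\Lambda$ and $\inf_j\A(\beta_j)>2\pi t_0>0$. Then a subsequence of $(\beta_j(t_0))$ converges smoothly to a loop.
\end{lem}

\begin{proof}
Along any of the flows, let $E:=\int\kappa^2\dd s$. Using $1/\Len\leq E/4\pi^2$, we have
\[
E'=-2\|\pd_s\kappa\|_2^2+\int\kappa^4\dd s\qquad\text{and}\qquad\|\kappa\|_\infty^2\leq\frac{E^2}{4\pi^2}+2E^{1/2}\|\pd_s\kappa\|_2.
\]
Hence $E'\leq-\|\pd_s\kappa\|_2^2+2E^3$. Since $\int E\dd t\leq\Lambda$, there is a time in $[0,t_0/2]$ at which $E\leq2\Lambda/t_0$. For a short time afterwards, of length independent of $j$, both $E$ and $\iint(\pd_s\kappa)^2$ are uniformly bounded. So $\|\kappa\|_\infty$ is uniformly bounded at some time $t_j\leq3t_0/4$.

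Pass to a subsequence along which $t_j$ converges. By the derivative estimates in Theorem \ref{thm:ggh}, a further subsequence of the flows converges smoothly, on a fixed open time interval in $(0,t_0)$, to a CSF of immersed closed curves of rotation index one.

This limit is embedded. Indeed, suppose that two sheets meet at some time. They are tangent there, since a transverse crossing would persist for large $j$. Locally in space and time they are graphs over a common line, and they are ordered, being limits of disjoint graphs. By the Strong Maximum Principle they coincide near the meeting point at that time. The limit curve is therefore a covering of a loop, and the degree is one because the rotation index is one. Continuous dependence (Theorem \ref{thm:ggh}) now carries the convergence forward to time $t_0$.
\end{proof}

\begin{cor}[Delayed regularity for crossing curves]\label{cor:smooth}
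Let $\alpha$ be a loop, and let $0\leq\delta<\min\{t,\A(\alpha(t))\}$. Then
\[
\{\beta(t) \,:\, \beta\in\J,\ \dS(\alpha,\beta)\leq\delta\}
\]
is pre-compact in the space of loops with the smooth topology. In particular, $|\pd_s^k\kappa|\leq C(\alpha,\delta,t,k)$ on all these loops.
\end{cor}

\begin{proof}
Fix $t_1\in(\delta,t)$. The lengths of the loops $\beta(t_1)$ are bounded by \eqref{lengthpt}. By \eqref{Sflow}, $\dS(\alpha(t_1),\beta(t_1))\leq\delta<\A(\alpha(t_1))$. So the closed regions bounded by $\alpha(t_1)$ and $\beta(t_1)$ meet, and the loops $\beta(t_1)$ lie in a fixed bounded set. Finally, $\A(\beta(t))\geq\A(\alpha(t))-\delta>0$ by \eqref{sandwich} and \eqref{Sflow}. Apply Lemma \ref{lem:compact} with $t_0=t-t_1$.
\end{proof}

\subsection{Initial traces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Existence of the trace.} Let $\gamma$ be a closed flow. If $T=0$, its trace is $\emptyset$. Otherwise fix $t\in(0,T)$. The lower bound in \eqref{Sflow} gives
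\[
\dS(\gamma(t_1),\gamma(t_2))\leq2\pi t+\dS(\gamma(t+t_1),\gamma(t+t_2)).
\]
The last term tends to zero as $t_1,t_2\searrow0$, because the flow is smooth at time $t$. Since $t$ can be arbitrarily small, $\gamma$ is Cauchy as time decreases to zero. This proves (i). By \eqref{sandwich}, the area extends continuously to $\widehat{\J}$, and $\A(\tr\gamma)=2\pi T$.

\emph{Uniqueness and continuity.} Apply \eqref{Sflow} to $\gamma(t_1)$ and $\gamma'(t_1)$, and let $t_1\searrow0$. This proves \eqref{twosided}. Its upper bound and Proposition \ref{prop:basic} show that flows with the same trace coincide. If $\gamma_j\to\gamma$, its lower bound gives $\limsup_j\dS(\tr\gamma_j,\tr\gamma)\leq2\pi t$ for every small $t>0$. Hence $\tr\gamma_j\to\tr\gamma$.

\emph{Existence of the flow.} Let $\gamma_j$ be closed flows whose traces converge to some $\xi\in\widehat{\J}$. We claim that $\gamma_j$ converges to a closed flow with trace $\xi$. We have $T_j\to T:=\A(\xi)/2\pi$. If $T=0$, then $\xi=\emptyset$ and the claim is trivial.

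Otherwise, fix $t\in(0,T)$ and $0<\delta<\min\{t/2,\,2\pi(T-t)\}$. By \eqref{twosided}, there is a $k$ such that $\A(\gamma_k(t))>\delta$ and
\[
\dS(\gamma_k(t/2),\gamma_j(t/2))\leq\delta\qquad\text{for all } j\geq k.
\]
Corollary \ref{cor:smooth}, applied to $\alpha=\gamma_k(t/2)$ for time $t/2$, shows that $(\gamma_j(t))_{j\geq k}$ is smoothly pre-compact among loops. Take a diagonal subsequence over $t=T/2,T/3,\dots$, and use continuous dependence for the other times. We find that every subsequence of $(\gamma_j)$ has a further subsequence converging to a closed flow. By the previous step, each such limit has trace $\xi$, and so all the limits coincide. This proves the claim, and with it (iii).

Finally, any $\xi\in\widehat{\J}$ is a limit of curves $\alpha_j\in\J$, and the flow of $\alpha_j$ has trace $\alpha_j$. The claim therefore gives the existence statement in (ii).
\end{proof}

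\section{The correspondence for graphical flows}\label{SEC:graph}

For graphs, the part of $\dS$ is played by the largest signed area between the graphs over an interval. We first show that this quantity can replace the $\mathrm{L}^1$ norm in the interior area-to-height estimate of \cite{So}, with the same factor $1/\pi$ in the magic time. The proof is a two-point barrier argument, in the tradition of Kruzhkov and of Andrews \& Clutterbuck \cite{AC}.

\begin{thm}[Delayed signed-area-to-height estimate]\label{thm:height}
Let $u$ be a smooth GCSF on $[-r,r]\times[0,t_0]$, and suppose that
\[
A:=\sup_{-r\leq x\leq y\leq r}\int_x^yu(\xi,0)\dd\xi<\pi t_0.
\]
Then
\[
u(0,t_0)\leq\frac{2(A+\pi t_0)}r+r\tan\left(\frac A{2t_0}\right).
\]
\end{thm}

\begin{proof}
On the triangle $-r\leq x\leq y\leq r$, the function $Z(x,y,t):=\int_x^yu(\xi,t)\dd\xi$ satisfies
\[
\pd_tZ=\tan^{-1}(\pd_x^2Z)+\tan^{-1}(\pd_y^2Z).
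\]
In particular $Z\leq A+\pi t_0$. Let $M:=(A+\pi t_0)/r^2$, choose $K>M+\frac12\tan(A/2t_0)$, and put
\[
B:=A\left(1-\frac t{t_0}\right)+K(y-x)\bigl(2r-(y-x)\bigr)+M(x^2+y^2).
\]
All three terms are non-negative. Hence $Z\leq B$ when $t=0$, when $x=y$, when $x=-r$ and when $y=r$. At a positive maximum of $Z-B$ we would therefore have $\pd_tZ\geq-A/t_0$ and
\[
\pd_x^2Z,\ \pd_y^2Z\leq2M-2K<-\tan(A/2t_0).
\]
This contradicts the equation for $Z$, so $Z\leq B$ everywhere. Set $t=t_0$ and $x=0$, divide by $y$, and let $y\searrow0$. We obtain $u(0,t_0)\leq2Kr$ for every permitted $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
(i) The GCSF equation says that $u\dd x+\tan^{-1}(\pd_xu)\dd t$ is closed. So there is a potential $w$ with
\[
\pd_xw=u\qquad\text{and}\qquad\pd_tw=\tan^{-1}(\pd_x^2w).
\]
As $|\pd_tw|<\pi/2$, the functions $w(t)$ converge uniformly to a continuous $w_0$ when $t\searrow0$, with
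\begin{equation}\label{wclose}
|w(t)-w_0|\leq\frac{\pi t}2.
\end{equation}
Hence $u(t)\to\pd_xw_0$ as distributions.

(ii) For uniqueness (cf.~\cite{CP}), take two flows with the same trace, and normalise their potentials to have the same limit $w_0$. By \eqref{wclose}, the difference $z$ of the potentials satisfies $|z|\leq\pi t$. Also $\pd_tz\leq\max\{\pd_x^2z,0\}$. Let $\eps>0$ and $T'<T$. If $z-\eps(x^2+3t)$ were positive somewhere on $\R\times[0,T']$, it would attain a positive maximum, at which $3\eps\leq\pd_tz\leq2\eps$. So $z\leq0$, and by symmetry $z=0$.

For existence, choose $w_0^j\in\mathrm{C}^\infty_{\mathrm{c}}(\R)$ converging to $w_0$ locally uniformly. Let $u^j$ be the GCSF starting from $\pd_xw_0^j$ given by Theorem \ref{thm:eh}, with potential $w^j$ starting from $w_0^j$. Fix a compact interval $J$ and times $0<t_1<t_2$. By equicontinuity there is an $r>0$ such that every $w_0^j$ has oscillation at most $t_1$ on $[x-r,x+r]$, for every $x\in J$. Theorem \ref{thm:height}, applied to translates of $\pm u^j$, then bounds $|u^j|$ on $J\times[t_1,t_2]$ independently of $j$. By Theorem \ref{thm:eh}, a subsequence converges locally smoothly on $\R\times(0,\infty)$ to a GCSF $u$. The bound \eqref{wclose} for $w^j$ passes to the limit, so $u$ has trace $\pd_xw_0$.

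(iii) A continuous $w_0$ has locally bounded variation exactly when $\pd_xw_0$ is a real-valued Radon measure, which is then non-atomic. The claim follows from Theorem \ref{thm:sob} and the uniqueness in (ii).
\end{proof}

\appendix

\section{Results from the literature}\label{app}

\begin{thm}[Gage--Hamilton--Grayson \cite{GH, Gr}, with standard parabolic theory]\label{thm:ggh}
A loop $\alpha$ has a unique CSF through loops on $[0,\A(\alpha)/2\pi)$. Its enclosed area decreases at rate $2\pi$, and its length tends to zero at the final time. Before that time, the flow depends continuously on $\alpha$ in the smooth topology, and smoothly on parameters. If $|\kappa|\leq K$ initially, then $|\pd_s^k\kappa|\leq C_kKt^{-k/2}$ for $0<t\leq cK^{-2}$, where $c>0$ and $C_k$ are universal.
\end{thm}

\begin{thm}[Angenent's Intersection Principle \cite{An}]\label{thm:ang}
For two distinct CSFs of loops, the number of intersection points is finite at positive times and non-increasing, and it drops whenever there is a tangency. In particular, initially transverse loops are tangent at only finitely many times.
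\end{thm}

\begin{thm}[Ecker \& Huisken \cite{EH}; Evans \& Spruck {\cite[Corollary 5.3]{ES}}]\label{thm:eh}
Every function in $\mathrm{C}^\infty_{\mathrm{c}}(\R)$ is the initial value of a smooth GCSF on $\R\times[0,\infty)$. A local bound for a GCSF gives an interior bound for its gradient. Consequently, by parabolic regularity theory, a locally uniformly bounded sequence of GCSFs on $\R\times(0,\infty)$ has a locally smoothly convergent subsequence.
\end{thm}

\begin{thm}[Sobnack {\cite[\S6]{So}}]\label{thm:sob}
Every non-atomic real-valued Radon measure on $\R$ is the weak limit as $t\searrow0$ of at least one dominated GCSF on $\R\times(0,\infty)$. Every dominated GCSF has such a measure as its weak limit.
\end{thm}

\end{document}
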